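\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{An asymptotic formula for the number of commuting pairs of integer matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $N_n(T)$ be the number of pairs of commuting $n\times n$ matrices with integer entries in $[-T,T]$. Browning, Sawin and V.~Y.~Wang proved that $T^{n^2+1}\ll N_n(T)\ll T^{n^2+2-2/(n+1)}$ and suggested that the lower bound is the true order. Chapman and Mudgal confirmed this for $n\le 3$.

We prove it for every $n\ge2$, in the stronger form
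$$N_n(T)=\frac{2(n+3)}{n+1}\,\frac{\zeta(n^2-2)}{\zeta(n^2-1)}\,(2T)^{n^2+1}+O_{n,\varepsilon}(T^{n^2+\varepsilon}).$$
The exponent $n^2$ in the error term cannot be lowered. The proof combines an induction on scales with two tools from the spectral characterization of graphs, the walk-matrix and the level of a rational matrix.
\end{abstract}

\section{Introduction}

How often do two matrices commute? Over a finite field the question was answered by Feit and Fine \cite{FF} in 1960. Over $\C$, the commuting pairs of order $n$ form an irreducible variety of dimension $n^2+n$, by the work of Motzkin and Taussky \cite{MT}.

Much less is known over the integers. For $n\ge2$ and real $T\ge1$, let $N_n(T)$ be the number of ordered pairs $(X,Y)$ of $n\times n$ matrices with entries in $\Z\cap[-T,T]$ and $XY=YX$. The dimension of the variety gives $N_n(T)\ll T^{n^2+n}$, while the pairs with $Y$ scalar give $N_n(T)\gg T^{n^2+1}$. Using exponential sums over finite fields, Browning, Sawin and V.~Y.~Wang \cite{BSW} proved that
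$$N_n(T)\ll T^{n^2+2-\frac{2}{n+1}},$$
and they suggested that the lower bound is sharp.

\begin{conjecture}[see \cite{BSW,CM}]
For every $n\ge2$ we have $N_n(T)\ll_n T^{n^2+1}$.
\end{conjecture}

Chapman and Mudgal \cite{CM} obtained an asymptotic formula for $n=2$ and proved the conjectured upper bound for $n=3$. To our knowledge, the bound of \cite{BSW} has remained the best one for $n\ge4$, and no asymptotic formula was known for any $n\ge3$. Our result is the following.

\begin{theorem}\label{main}
Conjecture 1 holds. More precisely, for all $n\ge 2$ and $\varepsilon>0$,
$$N_n(T)=\kappa_n(2T)^{n^2+1}+O_{n,\varepsilon}(T^{n^2+\varepsilon}),\qquad
\kappa_n=\frac{2(n+3)}{n+1}\,\frac{\zeta(n^2-2)}{\zeta(n^2-1)}.$$
For all but $O_{n,\varepsilon}(T^{n^2+\varepsilon})$ of the pairs counted, the matrices $I,X,Y$ are linearly dependent.
\end{theorem}

The pairs with $Y$ scalar make $N_n(T)$ jump by $\gg T^{n^2}$ at each integer $T$. So the error term is best possible up to the factor $T^\varepsilon$.

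The idea that separates the main term from the error term comes from spectral graph theory. W.~Wang and Xu \cite{WX} observed that if the walk-matrix of a graph is non-singular, then each generalized cospectral mate of the graph is given by a unique rational matrix $Q$, the quotient of two walk-matrices. The problem then becomes one about the common denominator of $Q$, called its level. This is the basis of W.~Wang's arithmetic criterion \cite{W}.

We use the same mechanism, although we do not need the analysis at individual primes carried out in \cite{W}. Suppose that we know the first row and column of $Y$, and all of $X$ except one corner entry. The walk-matrix then produces a rational matrix $Q$, and the missing entry is determined modulo the level of $Q$. If $Q$ is scalar, then $I,X,Y$ are dependent. If it is not, then on average only boundedly many values of the missing entry survive, which saves a factor $T$.

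The second ingredient is an induction on scales, which controls the matrices whose centralizers contain unusually many small integral points. It is in the spirit of Davenport's shrinking arguments \cite{D}, and it rests on a variant of a theorem of Flanders \cite{F} on linear spaces of matrices.

Section 2 collects the standard facts that we need. Theorem \ref{main} is proved in Section 3. Section 4 treats the equation $XY-YX=M$, and Section 5 lists some remaining questions.

\section{Preliminaries}

We write $|\cdot|$ for the largest absolute value of an entry of a vector or matrix. Implied constants depend only on the dimensions and on $\varepsilon$, and we always assume $0<\varepsilon<1$.

Let $A$ be a rational $m\times m$ matrix and let $v\in\Q^m$. The \textit{walk-matrix} of $(A,v)$ is
$$W(A,v)=[v,Av,\dots,A^{m-1}v].$$
The pair $(A,v)$ is \textit{controllable} if $\det W(A,v)\ne0$. The \textit{level} of a rational matrix $Q$ is the least common denominator $\ell$ of its entries. Thus, for $t\in\Z$, the matrix $tQ$ is integral if and only if $\ell\mid t$.

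\begin{lemma}[cf.\ \cite{WX,W}]\label{walk}
Let $(A,v)$ be controllable and let $v'\in\Q^m$. There is exactly one rational matrix $Q$ with $QA=AQ$ and $Qv=v'$, namely $Q=W(A,v')W(A,v)^{-1}$.
\end{lemma}

\begin{proof}
We have $v'=h(A)v$ for some rational polynomial $h$, and $Q=h(A)$ has both properties. Any $Q$ with these properties satisfies $QW(A,v)=W(A,v')$.
\end{proof}

For a complex $n\times n$ matrix $Z$, let $c(Z)$ be the dimension of its centralizer. Let $g(Z)$ be the largest geometric multiplicity of an eigenvalue of $Z$. This is also the number of non-constant entries in the Smith normal form of $tI-Z$. For each $g$, the condition $g(Z)\le g$ is Zariski open.

\begin{theorem}[Frobenius; see {\cite[Ch.~VIII]{G}}]\label{frob}
If the non-constant invariant factors of $Z$ have degrees $d_1,\dots,d_g$, then $c(Z)=\sum_{i,j}\min(d_i,d_j)$. In particular:

(i) $c(Z)\le g(Z)\,n$, and if equality holds then the characteristic polynomial of $Z$ is a $g(Z)$-th power;

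(ii) $c(Z)\le (n-1)^2+1$ if $Z$ is not scalar.
\end{theorem}

For a subspace $V\subseteq\Q^D$ and $T>0$, put
$$\nu(V,T)=\#\{z\in V\cap\Z^D:\ |z|\le T\}.$$
The constants in the next lemma do not depend on $V$.

\begin{lemma}\label{lattice}
Let $V\subseteq \Q^D$ have dimension $r$, and let $T>0$.

(i) For $R\ge1$ we have $\nu(V,RT)\le(5R)^r\nu(V,T)$.

(ii) Suppose that $V$ is spanned by integral vectors of norm at most $T$. Let $f$ be a polynomial of degree at most $D$ that does not vanish identically on $V$. Then
$$\nu(V,T)\le (D+1)^D\,\#\{z\in V\cap\Z^D:\ |z|\le (D^2+1)T,\ f(z)\ne0\}.$$
\end{lemma}

\begin{proof}
(i) By the usual volume argument, the ball of radius $RT$ in the real span of $V$ is covered by at most $(4R+1)^r$ balls of radius $T/2$. Taking differences shows that each of these contains at most $\nu(V,T)$ integral points.

(ii) Let $b_1,\dots,b_r$ be a basis of $V$ consisting of integral vectors of norm at most $T$. For each $z$ counted by $\nu(V,T)$, the polynomial $f(z+\sum t_ib_i)$ in $t_1,\dots,t_r$ is non-zero and has degree at most $D$. Hence it is non-zero at some point of $\{0,\dots,D\}^r$. The resulting map $z\mapsto z+\sum t_ib_i$ is at most $(D+1)^r$-to-one.
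\end{proof}

\section{Proof of Theorem 1.1}

We begin with the rescaling step. It will be used twice, so we state it for an arbitrary alternating bilinear map $\beta$ from $\Q^D\times\Q^D$ to a rational vector space. For $x\in\Q^D$ put
$$x^\perp=\{y\in\Q^D:\ \beta(x,y)=0\},\qquad \rho(x)=D-\dim x^\perp .$$
Thus $\rho(x)$ is the rank of the linear map $\beta(x,\cdot)$, and $y\in x^\perp$ if and only if $x\in y^\perp$. For $s\in\{0,1\}$, call a subspace $U\subseteq\Q^D$ \textit{$s$-good} if every non-zero subspace $V\subseteq U$ contains a vector $z$ with $\rho(z)\ge\dim V+s$.

\begin{lemma}\label{scale}
For each $K\ge2$ there is a constant $C=C(D,\varepsilon,K)$, independent of $\beta$, with the following property. Let $T>0$, and let $\cG\subseteq\Z^D$ be a set of vectors of norm at most $T$. For each $x\in\cG$ let $U_x\subseteq x^\perp$ be an $s$-good subspace, and let $\cG^*$ be the set of non-zero integral vectors in $\bigcup_{x\in\cG}U_x$. Then, for some $S$ with $K\le S\le C$,
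$$\sum_{x\in\cG}\nu(U_x,T)\le C\,\#\cG+\frac{S^{D-s+\varepsilon}}{K}\sum_{z\in\cG^*,\ |z|\le T/S}\nu(z^\perp,T/S).$$
\end{lemma}

\begin{proof}
Let $R_0$ be large in terms of $D,\varepsilon,K$. For $1\le j\le D+1$ put
$$R_j=R_{j-1}^{2D/\varepsilon},\qquad S_j=R_j/(D^2+1).$$
We may assume that $S_j\ge K$ for all $j$. Write
$$\Sigma_j=\sum_{z\in\cG^*,\ |z|\le T/S_j}\nu(z^\perp,T/S_j).$$
In this proof, implied constants depend only on $D$.

Fix $x\in\cG$. Let $V_j$ be the span of the integral vectors of $U_x$ of norm at most $T/R_j$. The chain $V_0\supseteq\dots\supseteq V_{D+1}$ has two equal consecutive terms, say $V_{j-1}=V_j=V$. Put $r=\dim V$ and assign to $x$ the type $(j,r)$. Two applications of Lemma \ref{lattice}(i) give
\begin{equation}\label{e1}
\nu(U_x,T)\ll R_{j-1}^D\,\nu(V,T/R_{j-1})\ll S_j^{\,r+\varepsilon/2}\,\nu(V,T/R_j).
\end{equation}

\noindent\textbf{Case 1.} $r=0$. The right side of (\ref{e1}) is at most $S_{D+1}$. These $x$ are covered by the term $C\,\#\cG$.

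\noindent\textbf{Case 2.} $r\ge1$. Since $U_x$ is $s$-good, some minor of order $r+s\le D$ of the matrix of $\beta(z,\cdot)$ is a non-zero polynomial in $z\in V$. By Lemma \ref{lattice}(ii),
$$\nu(V,T/R_j)\ll\#\{z\in U_x\cap\Z^D:\ |z|\le T/S_j,\ \rho(z)\ge r+s\}.$$
Every $z$ counted here lies in $\cG^*$. It arises only from vectors $x\in z^\perp$, and $\dim z^\perp\le D-r-s$. So the number of $x$ from which it arises is at most
$$\nu(z^\perp,T)\ll S_j^{\,D-r-s}\,\nu(z^\perp,T/S_j).$$
Hence the sum of (\ref{e1}) over all $x$ of type $(j,r)$ is $\ll S_j^{\,D-s+\varepsilon/2}\Sigma_j$.

There are at most $D(D+1)$ types in Case 2. If $R_0$ is large enough, their total contribution is at most $K^{-1}\max_j S_j^{\,D-s+\varepsilon}\Sigma_j$. Take $S=S_j$ for an index $j$ attaining the maximum.
\end{proof}

The next lemma will show that centralizers are $1$-good for the commutator. The isotropic subspace in its proof is adapted from the classical argument for spaces of matrices of bounded rank \cite{F}.

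\begin{lemma}\label{space}
Let $V$ be a linear space of complex $n\times n$ matrices with $I\in V$ and $\dim V=r+1$, where $1\le r\le(n-1)^2$. Then some $Z\in V$ satisfies $n^2-c(Z)\ge r+1$.
\end{lemma}

\begin{proof}
Let $g=\min_{Z\in V}g(Z)$ and $k=n-g$. Then $k\ge1$, because $V$ contains a non-scalar matrix. The matrices $Z\in V$ with $g(Z)=g$ form a dense open set, and by Theorem \ref{frob}(i) they satisfy
\begin{equation}\label{e2}
n^2-c(Z)\ge kn.
\end{equation}
If $g=1$, then $kn=n^2-n>r$ and we are done. So let $g\ge2$.

We first show that $r\le kn$. The matrices of rank at most $k$ form a proper closed subset of $V$, and this subset maps onto $V/\C I$. It therefore has an irreducible component $\cH$ of dimension $r$ whose image is dense in $V/\C I$. Let $A$ be a smooth point of $\cH$ with $g(A)=g$. Such points are dense in $\cH$, and they have rank exactly $k$. Let $V'$ be the tangent space of $\cH$ at $A$, and write $V=V'\oplus\C B$.

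Choose bases of the source and the target, independently of each other, so that
$$A=\begin{pmatrix}I_k&0\\0&0\end{pmatrix},$$
and split every matrix into blocks in the same way. We are still free to multiply the $g\times g$ block $B_{22}$ on both sides by invertible matrices. Since $g\ge2$, we can use this to arrange that $\tr B_{22}=0$.

Let $Y\in V'$. By the implicit function theorem, $\cH$ contains a curve $A+tY+\gamma(t)B$ with $\gamma(t)=O(t^2)$. The rank along this curve is at most $k$, so the Schur complement of the upper left block vanishes:
$$tY_{22}+\gamma(t)B_{22}=t^2Y_{21}Y_{12}+O(t^3).$$
Hence $Y_{22}=0$ and $\tr(Y_{21}Y_{12})=0$. Consider the linear map $\pi(Y)=(Y_{12},Y_{21})$ on $V'$. Its image is totally isotropic for a non-degenerate quadratic form in $2kg$ variables, so it has dimension at most $kg$. Its kernel has dimension at most $k^2$. Thus $r\le kg+k^2=kn$.

Now suppose that the lemma fails. Then $r=kn$, we have $\dim\ker\pi=k^2$, and (\ref{e2}) is an equality on a dense subset of $V$. By Theorem \ref{frob}(i), the characteristic polynomials on this subset are $g$-th powers. This has two consequences. First, $g$ is a proper divisor of $n$, so $k\ge n/2$. Second, by continuity, no matrix in $V$ has a simple eigenvalue.

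Since $\dim\ker\pi=k^2$, the space $V$ contains every linear map that vanishes on $\ker A$ and has image in $\operatorname{im}A$. In particular it contains the map $y\mapsto f(y)u$ whenever $u\in\operatorname{im}A$ and $f$ is a linear form vanishing on $\ker A$. This map has a simple eigenvalue unless $f(u)=0$. Therefore $\operatorname{im}A\subseteq\ker A$, that is, $A^2=0$.

By density, every matrix in $\cH$ has square zero. So $\cH$ lies in the trace-zero hyperplane of $V$, and it equals this hyperplane because both have dimension $r$. Thus $\cH$ is a totally isotropic subspace for the non-degenerate form $\tr(Z^2)$ on the matrices of trace zero. This gives $r\le(n^2-1)/2<kn$, a contradiction.
\end{proof}

Our first use of Lemma \ref{scale} concerns the equations satisfied by the first rows and columns of two commuting matrices. For an integral $m\times m$ matrix $A$, and for $a=(u,v)$ and $b=(u',v')$ in $\Q^m\times\Q^m$, define
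$$\beta_A(a,b)=\bigl(u^{\mathsf T}A^kv'-u'^{\mathsf T}A^kv\bigr)_{0\le k<m}.$$

\begin{lemma}\label{border}
Suppose that $A$ has $m$ distinct eigenvalues. Let $P(T)$ be the number of pairs $a,b\in\Z^{2m}$ with $0<|a|\le T$, $|b|\le T$ and $\beta_A(a,b)=0$. Then $P(T)\ll T^{2m+\varepsilon}$, uniformly in $A$.
\end{lemma}

\begin{proof}
Take $D=2m$ and $\beta=\beta_A$. Express $v$ in a complex eigenbasis of $A$ and $u$ in the dual basis. Then $a$ becomes a list of vectors $a_i=(u_i,v_i)\in\C^2$, $1\le i\le m$. Call $\{i:a_i\ne0\}$ the support of $a$. The Vandermonde matrix of the eigenvalues is invertible, so $\beta_A(a,b)=0$ if and only if $a_i$ and $b_i$ are linearly dependent for every $i$. In particular,
\begin{equation}\label{e3}
\rho(a)=\#\{i:\ a_i\neq0\}.
\end{equation}

Let $U_a$ be the rational span of the vectors $((A^{\mathsf T})^ku,A^kv)$, $k\ge0$. Its complexification is $\bigoplus_i\C a_i$, so $U_a\subseteq a^\perp$. Let $V$ be a subspace of $U_a$, and let $J$ be the union of the supports of its elements. Then $\dim V\le \#J$. Some $z\in V$ has support $J$, because $V$ is not a finite union of proper subspaces. By (\ref{e3}), $U_a$ is $0$-good.

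Suppose that $\beta_A(a,b)=0$. For some $t\in\{0,\dots,m\}$, the support of $a+tb$ is the union of the supports of $a$ and $b$, since each index excludes at most one $t$. Then $b\in U_{a+tb}$. Hence, with $T'=(m+1)T$,
$$P(T)\le(m+1)\sum_{a\in\Z^D,\ |a|\le T'}\nu(U_a,T').$$
Apply Lemma \ref{scale} with $s=0$ and $K=2(m+1)^{D+2}$. For $T\ge1$ we obtain
$$P(T)\le C_1T^D+\frac12\Bigl(\frac{S}{m+1}\Bigr)^{D+\varepsilon}P\Bigl(\frac{(m+1)T}{S}\Bigr),$$
where $C_1=C_1(m,\varepsilon)$ and $S/(m+1)\ge2$. Since $P(T)=0$ for $T<1$, induction over dyadic ranges of $T$ gives $P(T)\le2C_1T^{D+\varepsilon}$.
\end{proof}

We now return to commuting matrices. Put $d=n^2-1$, and let $\cL_n\cong\Z^d$ be the lattice of integral $n\times n$ matrices whose $(n,n)$-entry is zero. For an integral matrix $X$ put $X^\circ=X-X_{nn}I\in\cL_n$, so that $|X^\circ|\le2|X|$. On the rational span of $\cL_n$ we use $\beta(X,Y)=XY-YX$. Then
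$$\dim X^\perp=c(X)-1,\qquad \rho(X)=n^2-c(X).$$

Let $E_n(T)$ be the number of ordered pairs of linearly independent commuting elements of $\cL_n$ of norm at most $T$. Let $\cB(T)$ be the set of matrices that occur in these pairs. Our aim is the bound
\begin{equation}\label{goal}
E_n(T)\ll T^{n^2-2+\varepsilon}.
\end{equation}

For $n\ge3$ put $m=n-1$. For non-zero $A\in\cL_m$, let $\lambda(A)$ be the least norm of a non-zero element of $\cL_m$ that commutes with $A$. Clearly $1\le\lambda(A)\le|A|$. The saving of a factor $T$ comes from the following lemma.

\begin{lemma}\label{level}
Fix $A\in\cL_m$ with $0<|A|\le T$, and fix $u,v,u',v'\in\Z^m$ with $(A,v)$ controllable. Call $x\in\Z$ admissible if there is an integral matrix $A'$ with $|A'|\le2T$ such that
\begin{equation}\label{block}
X=\begin{pmatrix}x&u^{\mathsf T}\\ v&A\end{pmatrix}\quad\text{and}\quad
Y=\begin{pmatrix}0&u'^{\mathsf T}\\ v'&A'\end{pmatrix}
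\end{equation}
commute and $I,X,Y$ are linearly independent. Then at most $9T/\lambda(A)$ integers are admissible, and none is admissible unless $\beta_A((u,v),(u',v'))=0$.
\end{lemma}

\begin{proof}
Suppose that some $x$ is admissible. The two lower blocks of $XY=YX$ read
\begin{equation}\label{e4}
A'v=(A-xI)v',\qquad AA'-A'A=v'u^{\mathsf T}-vu'^{\mathsf T}.
\end{equation}
Multiplying the second equation by $A^k$ and taking traces shows that $\beta_A((u,v),(u',v'))=0$.

Let $Q=W(A,v')W(A,v)^{-1}$, and let $\ell$ be its level. We claim that $Q$ is not scalar. Indeed, suppose that $Q=\alpha I$, so that $v'=\alpha v$. Then $Y-\alpha X+\alpha xI$ commutes with $X$ and annihilates the first unit vector $e_1$. For $k\ge1$, the last $m$ coordinates of $X^ke_1$ equal $A^{k-1}v$ plus a combination of $v,\dots,A^{k-2}v$. So $(X,e_1)$ is controllable, and Lemma \ref{walk} gives $Y-\alpha X+\alpha xI=0$. This contradicts the independence of $I,X,Y$.

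Now let $x_1,x_2$ be admissible, with corresponding matrices $A'_1,A'_2$. By (\ref{e4}), the matrix $A'_1-A'_2$ commutes with $A$ and sends $v$ to $(x_2-x_1)v'$. By Lemma \ref{walk},
$$A'_1-A'_2=(x_2-x_1)Q.$$
The left side is integral, so $x_1\equiv x_2\pmod\ell$. If there are $t$ admissible integers, the largest and the smallest differ by at least $(t-1)\ell$, and hence $(t-1)|\ell Q|\le4T$. On the other hand, $(\ell Q)^\circ$ is a non-zero element of $\cL_m$ commuting with $A$, so $\lambda(A)\le2|\ell Q|$. Therefore $t\le1+8T/\lambda(A)\le9T/\lambda(A)$.
\end{proof}

\begin{lemma}\label{few}
Let $n\ge3$, and assume that (\ref{goal}) holds with $m=n-1$ in place of $n$. Then, for $1\le H\le T$,
$$\#\{X\in\cB(T):\ |X|\le H\}\ll H^{d-1+\varepsilon}(T/H)^n.$$
\end{lemma}

\begin{proof}
We first estimate the average of $1/\lambda(A)$. Let $1\le\mu\le H$. The line through a primitive vector $Z\in\cL_m$ with $|Z|\le\mu$ contains at most $3\mu/|Z|$ lattice points of norm at most $\mu$. Since $\cL_m$ has rank $m^2-1\ge3$, we get
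$$\sum_{0<|Z|\le\mu}\nu(Z^\perp,\mu)\le E_m(\mu)+\sum_{0<|Z|\le\mu}\Bigl(\frac{3\mu}{|Z|}\Bigr)^2\ll\mu^{m^2-1},$$
where $Z$ runs over $\cL_m$. By Theorem \ref{frob}(ii), $\dim Z^\perp\le(m-1)^2$. So, by Lemma \ref{lattice}(i), the number of $A\in\cL_m$ with $0<|A|\le H$ and $\lambda(A)\le\mu$ is at most
$$\sum_{0<|Z|\le\mu}\nu(Z^\perp,H)\ll(H/\mu)^{(m-1)^2}\mu^{m^2-1}=H^{(m-1)^2}\mu^{2m-2}.$$
Divide by $\mu$ and sum over $\mu=H,H/2,H/4,\dots$. As $2m-3\ge1$, this gives
\begin{equation}\label{e5}
\sum_{A\in\cL_m,\ 0<|A|\le H}\frac1{\lambda(A)}\ll H^{(m-1)^2+2m-3}=H^{m^2-2}.
\end{equation}

Now write $X\in\cB(T)$, $|X|\le H$, as in (\ref{block}), and note that $A\in\cL_m$. Consider the product of $\det W(A,v)$ and the discriminant of the characteristic polynomial of $A$. It is a non-zero polynomial on $\cL_n$, as one sees by taking $A$ diagonal with distinct entries and $v$ the all-one vector. It therefore vanishes for only $O(H^{d-1})$ matrices $X$, and we discard these.

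For each remaining $X$, choose a commuting $Y\in\cL_n$ that is independent of $X$ and has $|Y|\le T$. After subtracting $Y_{11}I$, it has the form (\ref{block}) with $|u'|,|v'|\le T$ and $|A'|\le2T$. Put $a=(u,v)$ and $b=(u',v')$. By Lemma \ref{level}, $\beta_A(a,b)=0$.

Fix $A$. Since $(A,v)$ is controllable, every coordinate of $v$ in an eigenbasis of $A$ is non-zero. By (\ref{e3}), the solutions $b$ of $\beta_A(a,b)=0$ form a space of dimension $m$. So Lemmas \ref{lattice}(i) and \ref{border} show that the number of possible pairs $(a,b)$ is
$$\ll (T/H)^mP(H)\ll(T/H)^mH^{2m+\varepsilon}.$$
For each of them, Lemma \ref{level} leaves at most $9T/\lambda(A)$ values of $x$. Summing over $A$ by means of (\ref{e5}), the number of remaining $X$ is
$$\ll T\,H^{m^2-2}\,(T/H)^m\,H^{2m+\varepsilon}=H^{m^2+2m-1+\varepsilon}(T/H)^{m+1}.$$
This is the required bound, because $d=m^2+2m$.
\end{proof}

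\begin{lemma}\label{indep}
The bound (\ref{goal}) holds for every $n\ge2$.
\end{lemma}

\begin{proof}
We use induction on $n$. By Theorem \ref{frob}(ii), $E_2(T)=0$. Let $n\ge3$ and $T\ge1$.

Let $F(T)$ be the number of pairs $(X,Y)$ with $X\in\cB(T)$, $Y\in\Q X\cap\cL_n$ and $|Y|\le T$. If $X\in\cB(T)$, then every non-zero lattice point of norm at most $T$ on the line $\Q X$ lies in $\cB(T)$. Group these lines by the norm of their primitive vectors. Lemma \ref{few} gives
\begin{equation}\label{e6}
F(T)\ll\sum_{H=T/2^i\ge1}H^{d-1+\varepsilon}(T/H)^{n+2}\ll T^{d-1+\varepsilon},
\end{equation}
since $d-1=n^2-2>n+2$.

Let $X\in\cB(T)$, and let $V\subseteq X^\perp$ have dimension $r\ge1$. By Theorem \ref{frob}(ii), $r\le(n-1)^2$. So Lemma \ref{space} applies to the complex span of $V$ and $I$. Adding a scalar to $Z$ does not change $c(Z)$. Hence some minor of order $r+1$ of $\beta(Z,\cdot)$ is a non-zero polynomial on the complex span of $V$, and therefore on $V$. This shows that $X^\perp$ is $1$-good.

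Apply Lemma \ref{scale} with $D=d$, $s=1$, $K=2$, $\cG=\cB(T)$ and $U_X=X^\perp$. A matrix $Z\in\cG^*$ with $|Z|\le T$ commutes with some $X\in\cB(T)$. It is either independent of $X$ or a non-zero multiple of $X$, and in both cases $Z\in\cB(T)$. Separating independent pairs from dependent ones, we find
$$\sum_{Z\in\cG^*,\ |Z|\le T/S}\nu(Z^\perp,T/S)\le E_n(T/S)+F(T).$$
Also $\#\cB(T)\le F(T)$, and $S$ is bounded in terms of $n$ and $\varepsilon$. So Lemma \ref{scale} and (\ref{e6}) yield
$$E_n(T)\le\sum_{X\in\cB(T)}\nu(X^\perp,T)\le C_2T^{d-1+\varepsilon}+\tfrac12S^{d-1+\varepsilon}E_n(T/S),$$
where $C_2=C_2(n,\varepsilon)$ and $S\ge2$. Since $E_n(T)=0$ for $T<1$, induction over dyadic ranges of $T$ gives $E_n(T)\le2C_2T^{d-1+\varepsilon}$.
\end{proof}

It remains to count the pairs for which $I,X,Y$ are dependent. All such pairs commute.

\begin{lemma}\label{dep}
The number of pairs of integral $n\times n$ matrices with $|X|,|Y|\le T$ and $I,X,Y$ linearly dependent is $\kappa_n(2T)^{n^2+1}+O(T^{n^2}\log 2T)$.
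\end{lemma}

\begin{proof}
Replacing $T$ by $\lfloor T\rfloor$ changes the main term by $O(T^{n^2})$, so let $T$ be an integer. For $Z\in\cL_n$, let $w(Z)$ be the number of $t\in\Z$ with $|Z+tI|\le T$. Let $r(Z)$ be the difference between the largest and the smallest diagonal entry of $Z$. If all off-diagonal entries of $Z$ lie in $[-T,T]$, then $w(Z)=\max(0,2T+1-r(Z))$. Otherwise $w(Z)=0$.

Apart from $O(T^2)$ pairs of scalar matrices, we have $(X^\circ,Y^\circ)=(aZ,bZ)$ with coprime integers $a,b$ and non-zero $Z\in\cL_n$. The triple $(a,b,Z)$ is unique up to a common sign. So we must evaluate
$$\sum_{(a:b)\in\mathbb P^1(\Q)}\ \sum_{Z\ne0}w(aZ)\,w(bZ).$$

Put $q=\max(|a|,|b|)$ and $p=\min(|a|,|b|)$. The inner sum is zero if $q>2T$. For $q\le2T$ it equals, up to the term $O(T^2)$ coming from $Z=0$,
$$\bigl(2\lfloor T/q\rfloor+1\bigr)^{n^2-n}\sum_{0\le r\le2T/q}\sigma(r)\,(2T+1-qr)(2T+1-pr).$$
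Here $\sigma(r)$ counts the possible diagonals with $r(Z)=r$. Thus $\sigma(0)=1$, and for $r\ge1$ we have $\sigma(r)=(r+1)^n-2r^n+(r-1)^n$, a polynomial with leading term $n(n-1)r^{n-2}$. Compare the sum with an integral, using
$$n(n-1)\int_0^1t^{n-2}(1-t)\Bigl(1-\frac pq\,t\Bigr)dt=1-\frac{n-1}{n+1}\cdot\frac pq .$$
We find that the inner sum is
$$\frac{(2T)^{d+2}}{q^d}\Bigl(1-\frac{n-1}{n+1}\cdot\frac pq\Bigr)+O\Bigl(\frac{T^{d+1}}{q^{d-1}}\Bigr).$$

For each $q\ge1$ there are $4\varphi(q)$ points $(a:b)$, where $\varphi$ is Euler's function, and the mean of $p/q$ over them is $1/2$. The total is therefore
$$\frac{2(n+3)}{n+1}(2T)^{d+2}\sum_{q\le2T}\frac{\varphi(q)}{q^d}+O\Bigl(T^{d+1}\sum_{q\le2T}q^{2-d}\Bigr).$$
Since $d\ge3$, the error is $O(T^{n^2}\log2T)$. Extending the first sum to all $q$ costs $O(T^4)$, and $\sum_{q\ge1}\varphi(q)q^{-d}=\zeta(d-1)/\zeta(d)$.
\end{proof}

The main theorem now follows.

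\begin{proof}[Proof of Theorem \ref{main}]
Let $(X,Y)$ be counted by $N_n(T)$, with $I,X,Y$ linearly independent. Then $(X^\circ,Y^\circ)$ is counted by $E_n(2T)$, and it arises from at most $(2T+1)^2$ pairs $(X,Y)$. By Lemma \ref{indep}, there are $O(T^{n^2+\varepsilon})$ such pairs. The other pairs are counted by Lemma \ref{dep}.
\end{proof}

\section{An extension to other commutators}

Theorem \ref{main} counts the representations of the zero matrix as a commutator. Its proof also shows that every other matrix has far fewer representations.

\begin{theorem}\label{ext}
Let $n\ge2$, and let $M$ be a non-zero integral $n\times n$ matrix. The number of integral solutions of $XY-YX=M$ with $|X|,|Y|\le T$ is $O_{n,\varepsilon}(T^{n^2+\varepsilon})$, uniformly in $M$.
\end{theorem}

\begin{proof}
If $(X,Y)$ is a solution, then $\tr M=0$, $\tr(MX)=0$ and $X^\circ\ne0$. So $X^\circ$ lies in the subspace $\Pi$ of the rational span of $\cL_n$ defined by $\tr(MZ)=0$. Since $M\ne0$ and $\tr M=0$, we have $\dim\Pi=d-1$. Lemma \ref{lattice}(i), together with $\nu(\Pi,1/2)=1$, gives $\nu(\Pi,H)\ll H^{d-1}$ for $H\ge1$.

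For fixed $X^\circ$, any two possible values of $Y^\circ$ differ by an element of $(X^\circ)^\perp$ of norm at most $4T$. Hence the number of pairs $(X^\circ,Y^\circ)$ is at most
$$E_n(4T)+\sum_{Z\in\Pi\cap\cL_n,\ 0<|Z|\le4T}\Bigl(\frac{12T}{|Z|}\Bigr)^2\ll T^{d-1+\varepsilon},$$
by Lemma \ref{indep} and because $d-1\ge2$. Each such pair comes from at most $(2T+1)^2$ solutions.
\end{proof}

For $n=2$ the exponent is sharp. Indeed, the matrices
$$X=\begin{pmatrix}s&a\\ b&s\end{pmatrix},\qquad Y=\begin{pmatrix}t&a'\\ b'&t\end{pmatrix},\qquad ab'-a'b=1,$$
give $\gg T^4$ solutions for $M=\operatorname{diag}(1,-1)$.

\section{Conclusions and future work}

We have determined $N_n(T)$ asymptotically for every $n\ge2$. The main term comes entirely from the pairs in which one matrix is a rational linear combination of the other and the identity.

Although the error term in Theorem \ref{main} is essentially optimal, we do not expect our bound for the remaining pairs to be sharp. For $n\ge3$, take $X$ to be a scalar matrix plus $\operatorname{diag}(1,0,\dots,0)$, and take $Y$ block diagonal with blocks of orders $1$ and $n-1$. This gives $\gg T^{n^2-2n+3}$ commuting pairs with $I,X,Y$ independent, against our upper bound $T^{n^2+\varepsilon}$. We leave the true exponent open.

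One may also count commuting pairs with entries in other finite sets. Mudgal \cite{M} studied arbitrary sets of reals when $n=2$, and the question for subsets of multiplicative groups of finite rank is raised in \cite{MOS}. Our argument relies on Lemma \ref{lattice}, so it does not apply to such sets as it stands.

\begin{thebibliography}{99}

\bibitem{BSW} T. Browning, W. Sawin, V. Y. Wang, Pairs of commuting integer matrices, arXiv:2409.01920.

\bibitem{CM} J. Chapman, A. Mudgal, On commuting integer matrices, arXiv:2504.15839.

\bibitem{D} H. Davenport, Cubic forms in thirty-two variables, Philos. Trans. Roy. Soc. London Ser. A 251 (1959) 193--232.

\bibitem{FF} W. Feit, N. J. Fine, Pairs of commuting matrices over a finite field, Duke Math. J. 27 (1960) 91--94.

\bibitem{F} H. Flanders, On spaces of linear transformations with bounded rank, J. London Math. Soc. 37 (1962) 10--16.

\bibitem{G} F. R. Gantmacher, The Theory of Matrices, Vol. 1, Chelsea, New York, 1959.

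\bibitem{MOS} A. Manning, A. Ostafe, I. E. Shparlinski, Counting matrices over finite rank multiplicative groups, arXiv:2502.07100.

\bibitem{MT} T. S. Motzkin, O. Taussky, Pairs of matrices with property L. II, Trans. Amer. Math. Soc. 80 (1955) 387--401.

\bibitem{M} A. Mudgal, On commuting pairs in arbitrary sets of $2\times2$ matrices, preprint, 2024.

\bibitem{W} W. Wang, A simple arithmetic criterion for graphs being determined by their generalized spectra, J. Combin. Theory Ser. B 122 (2017) 438--451.

\bibitem{WX} W. Wang, C.-X. Xu, A sufficient condition for a family of graphs being determined by their generalized spectra, European J. Combin. 27 (2006) 826--840.

\end{thebibliography}

\end{document}
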